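\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{mainthm}{\sc Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title[Marked action spectrum rigidity]{Marked action spectrum rigidity for three-dimensional Reeb flows with an application to ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{Pir}, Pirnapasov studies an area-preserving disc map by attaching a collar on which the action is under control. We attach such collars along closed Reeb orbits and prove that a contact form on a rational homology three-sphere is determined by the periods, rotation numbers and link types of these orbits, up to a diffeomorphism and a conformal factor arbitrarily close to $1$. No hyperbolicity or nondegeneracy is assumed. As an application, a star-shaped domain in $\R^4$ with finitely many closed characteristics has interior symplectomorphic to an open ellipsoid.
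\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a closed connected three-manifold with $H^1(Y;\R)=0$, and let $\lambda$ be a smooth contact form on $Y$ with Reeb vector field $R$. Put $\xi=\ker\lambda$, orient $Y$ by $\Omega=\lambda\wedge d\lambda$, and let $\vol(\lambda)=\int_Y\Omega$. We write $P(\lambda)$ for the set of simple closed Reeb orbits and $T(\gamma)$ for the period of $\gamma$.

Invariant measures of the Reeb flow are finite and may be signed. The invariant probability measures form a weakly compact set $\M(\lambda)$. We regard $\gamma\in P(\lambda)$ as an invariant measure of mass $T(\gamma)$. A \emph{weighted link} is a finite real combination of closed orbits. A measure is \emph{diffuse} if each closed orbit has measure zero.

Polar coordinates around $\gamma$ compactify $Y\setminus\gamma$ by a torus. The field $R$ extends smoothly to this \emph{blow-up}, and on the torus it generates the linearized flow on rays. Choose a closed one-form $\alpha_\gamma$ on the blow-up with integral $1$ on a positive meridian. The time average of $\alpha_\gamma(R)$ is the same on all orbits in the torus. We write it as $\rho(\gamma)/T(\gamma)$ and call $\rho(\gamma)$ the \emph{rotation number}. For an invariant measure $\mu$ put
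\[
\lk(\gamma,\mu)=\int_{Y\setminus\gamma}\alpha_\gamma(R)\,d\mu+\frac{\rho(\gamma)}{T(\gamma)}\,\mu(\gamma),
\]
and extend this linearly to weighted links in the first variable.

\begin{rem}\label{basic}
\leavevmode
\begin{itemize}
\item Two choices of $\alpha_\gamma$ differ by the differential of a function on the blow-up, so $\rho$ and $\lk$ are well defined. Compare \cite{Hry}.
\item For distinct closed orbits $\lk$ is the usual linking number, and $\lk(\gamma,\gamma)=\rho(\gamma)$. Thus $\lk$ is symmetric on weighted links.
\item By Stokes' theorem, $\int_Y\alpha_\gamma\wedge d\beta=\int_\gamma\beta$ for every smooth one-form $\beta$ on $Y$. In particular $\lk(\gamma,\Omega)=T(\gamma)$, which is the action--linking identity of \cite{BHS}.
\item The function $\lk(\gamma,\cdot)$ is continuous on $\M(\lambda)$, by Lemma \ref{collar} below.
\end{itemize}
\end{rem}

We say that $(Y,\lambda)$ and $(Y',\lambda')$ have the \emph{same marked action spectrum} if there is a bijection $\gamma\mapsto\gamma'$ from $P(\lambda)$ to $P(\lambda')$ such that:
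\begin{enumerate}
\item $T(\gamma')=T(\gamma)$ and $\rho(\gamma')=\rho(\gamma)$ for every $\gamma$;
\item for every finite collection $\gamma_1,\dots,\gamma_n$, some orientation-preserving diffeomorphism $Y\to Y'$ takes each oriented knot $\gamma_i$ to $\gamma_i'$.
\end{enumerate}
The diffeomorphisms in (2) need not be related to the flows or to one another.

To what extent do these data determine $\lambda$? This is the contact version of the marked length spectrum problem, which Otal \cite{Ota} and Croke \cite{Cro} solved for negatively curved surfaces. The answers known to us require special dynamics, such as an Anosov flow \cite{FO,BM} or a flow all of whose orbits are closed \cite{CM}. For general flows, a conjugacy is known to preserve $\vol(\lambda)$ if it is $C^1$ \cite{CK}, and helicity is invariant under volume-preserving topological conjugacies \cite{ES}. In the opposite direction, the interior of a star-shaped domain determines the periods on a nondegenerate boundary \cite{CFHW}, but in general it does not determine the boundary flow \cite{EH}.

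One cannot recover $\lambda$ exactly. There are Reeb flows on $S^3$ with two closed orbits and a dense orbit \cite{Kat,AGZ}, and by Proposition \ref{two} they have the marked action spectrum of an ellipsoid. So we use the contact Banach--Mazur pseudodistance (compare \cite{RZ})
\[
d(\lambda,\lambda')=\inf\big\{\max|f| \;:\; \psi^*\lambda'=e^f\lambda\text{ for a diffeomorphism }\psi:Y\to Y'\big\}.
\]

\begin{mainthm}\label{main}
If two contact forms on rational homology three-spheres have the same marked action spectrum, then $d(\lambda,\lambda')=0$. In particular, the contact structures are diffeomorphic and the volumes are equal.
\end{mainthm}

The method comes from Pirnapasov's proof \cite{Pir} of Hutchings' inequality \cite{Hut16} for arbitrary disc maps. He extends the map over a collar with bounded action, applies a consequence of the volume formula in embedded contact homology to the extension, and removes the bounded error by homogeneity. Here the boundary tori of the blow-up take the place of the boundary circle. We thicken closed orbits into solid tori on which the flow is linear, and let these tori grow until they carry almost all of the volume. If the orbits and the sizes of the tori are well chosen, this moves $\lambda$ very little with respect to $d$.

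Call a weighted link $K$ \emph{$\eps$-balanced} if its weights are positive and rational, and $|\lk(K,\mu)-1|<\eps$ for every $\mu\in\M(\lambda)$. Theorem \ref{main} rests on two statements.

\begin{thm}\label{ineq}
There is $\kappa_0\in(0,1]$, depending only on $\lambda$, with the following property. Let $\nu\ge0$ be a diffuse invariant measure with $\nu(Y)\le\kappa_0$. Let $m$ be an invariant measure with
\[
\lk(\gamma,m)\le T(\gamma)\qquad\text{for all }\gamma\in P(\lambda).
\]
Assume that $m$ is a weighted link or that $\nu=0$, and put $\lk(m,0)=0$. Then
\begin{equation}\label{crude}
m(Y)+\lk(m,\nu)\le 9\vol(\lambda)+20.
\end{equation}
\end{thm}

\begin{thm}\label{compare}
Let $\eps<1/10$, and let $K=\sum w_i\gamma_i$ and $K'=\sum w_i\gamma_i'$ be $\eps$-balanced for $\lambda$ and $\lambda'$ respectively. Suppose that $\rho(\gamma_i)=\rho(\gamma_i')$ for all $i$, and that an orientation-preserving diffeomorphism $Y\to Y'$ takes each oriented knot $\gamma_i$ to $\gamma_i'$. Then $d(\lambda,\lambda')\le10\eps$.
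\end{thm}

The size of the constant in \eqref{crude} does not matter, because the left side is homogeneous in $m$.

\begin{proof}[Proof of Theorem \ref{main}]
Consider the closed convex cone in $C(\M(\lambda))$ generated by the functions $\lk(\gamma,\cdot)$. Suppose that it does not contain $1$. The Hahn--Banach theorem gives a signed measure $\pi$ on $\M(\lambda)$ such that $m=\int\mu\,d\pi(\mu)$ satisfies $m(Y)>0$ and $\lk(\gamma,m)\le0$ for all $\gamma$. A large multiple of $m$ then contradicts \eqref{crude} with $\nu=0$. Hence for every $\eps>0$ there is an $\eps$-balanced link $K=\sum w_i\gamma_i$ for $\lambda$. Likewise there is one, say $K^*$, for $\lambda'$.

We show that $K'=\sum w_i\gamma_i'$ is also balanced. Put $L=K'-K^*$. The spectra agree, so $\lk(K',\gamma')=\lk(K,\gamma)$, and therefore
\[
|\lk(\gamma',L)|\le2\eps T(\gamma')\qquad\text{for all }\gamma'\in P(\lambda').
\]
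Let $\mu\in\M(\lambda')$ be diffuse. Apply Theorem \ref{ineq} on $Y'$ to $m=\pm L/(2\eps)$, first with $\nu=0$ and then with $\nu=\kappa_0\mu$. This gives $|\lk(L,\mu)|\le C\eps$, where $C\ge2$ depends only on $\lambda'$. Every $\mu\in\M(\lambda')$ is a countable convex combination of normalized closed orbits and a diffuse measure, so the same bound holds for it. Thus $K$ and $K'$ are both $(C+1)\eps$-balanced. Apply Theorem \ref{compare} and let $\eps\to0$.
\end{proof}

\subsection*{Applications to conjugacies and to star-shaped domains}
The first application covers, in particular, topologically conjugate Reeb flows. The conjugacy need not preserve volume.

\begin{cor}\label{conj}
Suppose that a homeomorphism $h:Y\to Y'$ of rational homology three-spheres takes oriented Reeb orbits of $\lambda$ to those of $\lambda'$ and preserves the periods of closed orbits. Then $d(\lambda,\lambda')=0$.
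\end{cor}

\begin{proof}
We describe $\rho(\gamma)$ topologically, as in Naishul's theorem \cite{Nai}. Let $N$ be a thin closed tube around $\gamma$. There are arbitrarily long orbit segments in $N$ with endpoints in a fixed compact subset of $N\setminus\gamma$. Indeed, if a set of positive volume stays in $N$ for all positive or all negative times, this follows from Poincar\'e recurrence. Otherwise almost every point of $N$ lies on a segment in $N$ with ends on $\partial N$, and this segment is long if the point is near $\gamma$.

Close these segments by paths of bounded length in a compact part of $N\setminus\gamma$. For the resulting loops, the linking number with $\gamma$ divided by the class in $H_1(N)=\Z$ is as close to $\rho(\gamma)$ as we wish, provided that $N$ is thin and the segments are long. The images of these loops under $h$ compute $\rho(h(\gamma))$ in the same way. Hence $h$ multiplies all linking and rotation numbers by $\deg h$.

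Suppose that $\deg h=-1$. In the notation of the preceding proof, Theorem \ref{ineq} then applies to $(K'+K^*)/(2\eps)$ and gives $K^*(Y')=O(\eps)$. This is impossible, because $K^*(Y')=\lk(K^*,\Omega')\ge(1-\eps)\vol(\lambda')$. So $h$ preserves orientation. Topologically equivalent smooth links are smoothly equivalent, and Theorem \ref{main} applies.
\end{proof}

A \emph{star-shaped domain} is a compact domain $X\subset\R^4$ around the origin whose smooth boundary is transverse to the radial vector field. The boundary carries the contact form $\frac12\sum(x_j\,dy_j-y_j\,dx_j)$, whose simple closed Reeb orbits are the closed characteristics.

\begin{cor}\label{domains}
Suppose that the boundaries of two star-shaped domains $X,X'$ have the same marked action spectrum. Then for every $c>1$ there is a symplectomorphism $\Phi$ of $\R^4$ with $c^{-1}X'\subset\Phi(X)\subset cX'$. In particular, all symplectic capacities of $X$ and $X'$ agree.
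\end{cor}

\begin{proof}
Take $\psi^*\lambda'=e^f\lambda$ with $|f|<2\log c$. The map $sx\mapsto se^{-f(x)/2}\psi(x)$, for $x\in\partial X$ and $s>0$, is a homogeneous symplectomorphism of $\R^4\setminus\{0\}$. The group of coorientation-preserving contactomorphisms of the standard $S^3$ is connected \cite{Eli}, so this map is generated by a homogeneous Hamiltonian. Cut the Hamiltonian off near the origin.
\end{proof}

For the last application we need the following result of Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu.

\begin{prop}[\cite{CHHL1,CHHL2}]\label{two}
If a contact form on $S^3$ has finitely many simple closed orbits, then it has exactly two. They form a Hopf link with linking number $1$. If their periods are $a$ and $b$, then $a/b$ is irrational and their rotation numbers are $a/b$ and $b/a$.
\end{prop}

The same authors show that the contact volume is $ab$, which is the analogue of the Calabi identity for pseudo-rotations in \cite{Pir}. We can now identify the domain itself.

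\begin{thm}\label{ellipsoid}
If the boundary of a star-shaped domain $X\subset\R^4$ has finitely many closed characteristics, then the interior of $X$ is symplectomorphic to an open ellipsoid.
\end{thm}

\begin{proof}
By Proposition \ref{two}, $\partial X$ has the same marked action spectrum as the boundary of $E=\{\pi|z_1|^2/a+\pi|z_2|^2/b\le1\}$. Let $s_n$ increase strictly to $1$. Corollary \ref{domains}, applied to $s_nE$ and $s_nX$, gives symplectic embeddings $j_n:s_nE\to\operatorname{int}X$ whose images exhaust $\operatorname{int}X$, each lying in the interior of the next.

By a theorem of McDuff \cite{McD}, the space of symplectic embeddings of a closed four-dimensional ellipsoid into an open one is path connected. Hence $j_{n+1}^{-1}j_n$ extends to a compactly supported symplectomorphism $g$ of $\operatorname{int}(s_{n+1}E)$. Replacing $j_{n+1}$ by $j_{n+1}g$, we arrange inductively that $j_{n+1}$ extends $j_n$. The union of these maps is the required symplectomorphism.
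\end{proof}

\begin{rem}
Several other ideas are borrowed. Colin, Dehornoy, Hryniewicz and Rechtman \cite{CDHR} use links that approximate the Liouville measure of a generic form to build Birkhoff sections. Duality between invariant measures and one-forms goes back to Schwartzman, Fried and Sullivan; see \cite{Hry}. We differentiate spectral invariants as Irie does in \cite{Iri}. The thickening is a form of Lalonde--McDuff inflation, and the last step of Theorem \ref{compare} is a quantitative version of Giroux's argument that an open book determines its contact structure \cite{Gir}. For later work on the mean action of disc maps, see \cite{BLP,ACPS}.
\end{rem}

\begin{rem}
We do not treat manifolds with $b_1>0$, where the two-forms constructed below need not be exact. Nor do we prove that the interiors in Corollary \ref{domains} are always symplectomorphic.
\end{rem}

\section{Collars for closed orbits and invariant measures}

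We recall Gray's argument. Let $\lambda_s$ be a smooth path of contact forms with Reeb fields $R_s$. Put $h_s=\dot\lambda_s(R_s)$ and define $V_s$ by
\begin{equation}\label{grayfield}
\lambda_s(V_s)=0,\qquad i_{V_s}d\lambda_s=h_s\lambda_s-\dot\lambda_s.
\end{equation}
The flow $\Psi_s$ of $V_s$ satisfies
\begin{equation}\label{gray}
\Psi_s^*\lambda_s=\exp\Big(\int_0^s h_u\circ\Psi_u\,du\Big)\lambda_0.
\end{equation}

Fix a metric in which $R$ is a unit vector orthogonal to $\xi$, and a metric connection on $\xi$. Along a Reeb trajectory $\ell$, trivialize $\xi$ by parallel transport and use
\[
(t,v)\longmapsto\exp_{\ell(t)}v,\qquad v=re^{2\pi i\theta},\quad r<r_0,
\]
as local coordinates. Here $r_0$ is small and independent of $\ell$. In these coordinates $R=\partial_t+O(r)$, uniformly in $\ell$.

An \emph{angle form} is a closed one-form $\eta$ in the variables $(t,\theta)$ which is positive on the $\theta$-circles and has integral $1$ on them. We only use $d\theta$ and angle forms defined on a tube around a closed orbit. Let $Z$ span the kernel of $dr\wedge\eta$, with $\lambda(Z)=1$. For small $r>0$,
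\begin{equation}\label{angle}
|\eta|\le C/r,\qquad |Z-R|\le Cr,\qquad |\eta(R)|\le C.
\end{equation}
For $\eta=d\theta$ these hold with a constant $C_0\ge1$ independent of $\ell$. Fix a smooth nondecreasing function $\chi$ which is $0$ on $[0,1/2]$ and $1$ on $[1,\infty)$. For small $\delta$,
\begin{equation}\label{thom}
d\chi(r/\delta)\wedge\eta=p\,i_Z\Omega,\qquad 0\le p\le C\delta^{-2}.
\end{equation}
This is a Thom form of the trajectory. Note that every closed two-form on $Y$ is exact.

\begin{lem}\label{collar}
For $\gamma\in P(\lambda)$ and $\eps>0$ there is an angle form $\eta_\gamma=d\vartheta-\omega\,dt$ around $\gamma$, with $\vartheta$ valued in $\R/\Z$ and $\omega\in\R$, such that $|\eta_\gamma(R)|<\eps$ near $\gamma$ and the following holds. If $\delta$ is small and $d\beta=d\chi(r/\delta)\wedge\eta_\gamma$, then for every invariant $\mu$,
\begin{equation}\label{lkbeta}
\lk(\gamma,\mu)=\int_Y\beta(R)\,d\mu+\int_{Y\setminus\gamma}\big(1-\chi(r/\delta)\big)\eta_\gamma(R)\,d\mu.
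\end{equation}
In particular, $\lk(\gamma,\cdot)$ is a uniform limit of continuous functions on $\M(\lambda)$.
\end{lem}

\begin{proof}
Let $\theta_0$ be the angle in a periodic orthonormal frame along $\gamma$, and let $\varphi^s$ be the flow on the boundary torus. On the universal cover, $\theta_0\circ\varphi^s-\theta_0-\omega s$ is bounded for a unique $\omega$. We use the classical average
\[
\vartheta=\frac1N\int_0^N(\theta_0\circ\varphi^s-\omega s)\,ds.
\]
It has positive derivative in $\theta_0$, and $\vartheta-\theta_0$ is a function on the torus. Its derivative along the flow is $(\theta_0\circ\varphi^N-\theta_0)/N=\omega+O(1/N)$. Hence, for large $N$, the function $\eta_\gamma(R)$ is small near the torus and has time average zero on it.

We may take $\alpha_\gamma=\beta+(1-\chi(r/\delta))\eta_\gamma$. Then $\rho(\gamma)=\int_\gamma\beta$, and \eqref{lkbeta} follows.
\end{proof}

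We now superpose these Thom forms. For $x\in Y$, the points $y$ such that $x=\exp_yv$ with $v\in\xi_y$ and $|v|<r_0$ form a disc $D_x$ transverse to $R$. An invariant measure $\mu$ is locally the product of $dt$ and a transverse measure, so it induces a measure $\mu_x$ on $D_x$. Atoms of $\mu_x$ lie on closed orbits. The local trajectory through $y\in D_x$ defines coordinates near $x$. We write $r_y$ for their radius and put $E_y=r_y\partial_{r_y}$. Thus $E_y(x)=-\exp_x^{-1}y$.

\emph{Collar data} consist of a finite union $F$ of closed orbits, a form $\eta_\gamma$ from Lemma \ref{collar} for each $\gamma\subset F$, a number $Q\ge1$, and a small $\delta_1>0$. Put $(\eta_y,Q_y)=(\eta_\gamma,Q)$ if $y\in\gamma\subset F$, and $(\eta_y,Q_y)=(d\theta,1)$ otherwise. For $\delta\le\delta_1$ define
\[
\chi_y^\delta=\chi\Big(\frac{r_y}{Q_y\delta}\Big),\qquad
\tau_y^\delta=d\chi_y^\delta\wedge\eta_y=p_y\,i_{Z_y}\Omega,\qquad
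\tau_\mu^\delta(x)=\int_{D_x}\tau_y^\delta(x)\,d\mu_x(y).
\]
In a flow box, $\tau_\mu^\delta$ is the integral of a family of Thom forms against a fixed transverse measure. It is therefore smooth and closed, and for every smooth one-form $\alpha$,
\begin{equation}\label{weak}
\lim_{\delta\to0}\int_Y\alpha\wedge\tau_\mu^\delta=\int_Y\alpha(R)\,d\mu.
\end{equation}
Once a primitive $\beta_\mu^{\delta_1}$ of $\tau_\mu^{\delta_1}$ is chosen, a primitive of $\tau_\mu^\delta$ is given by
\begin{equation}\label{prim}
\beta_\mu^\delta=\beta_\mu^{\delta_1}+\int_{D_x}(\chi_y^\delta-\chi_y^{\delta_1})\,\eta_y\,d\mu_x(y).
\end{equation}

A vector at $x$ is \emph{$\delta$-admissible} if it lies in the closed convex hull of $R(x)$ and the vectors $Z_y(x)$ with $0<r_y\le Q_y\delta$. Such a vector $Z$ satisfies $\lambda(Z)=1$ and $Z=R+O(\delta)$. If $\mu\ge0$, then at each point
\begin{equation}\label{kernel}
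d\lambda+\tau_\mu^\delta=D\,i_Z\Omega,\qquad \tau_\mu^\delta=(D-1)\,i_{\widetilde Z}\Omega,\qquad D=1+\int p_y\,d\mu_x,
\end{equation}
with $Z$ and $\widetilde Z$ admissible.

\begin{lem}\label{pointwise}
Let $\bar\mu\ge0$ be an invariant measure. There are collar data, with $F$ containing any given finite set of closed orbits and $\delta_1$ arbitrarily small, such that:
\begin{enumerate}
\item every closed orbit outside $F$ has transverse $\bar\mu$-mass at most $1/(20C_0)$;
\item $|\beta_\mu^\delta(Z)-\beta_\mu^{\delta_1}(Z)|\le1/20$ whenever $\mu$ is invariant, $|\mu|\le\bar\mu$, $\delta\le\delta_1$, and $Z$ is $\delta$-admissible.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $F$ so that all other closed orbits have transverse mass less than $\eps'=1/(200C_0^2)$. We then choose the $\eta_\gamma$, $Q$ and $\delta_1$, in this order. By compactness, for small $\delta_1$ and every $x$, the set $\{r_y\le Q\delta_1\}\subset D_x$ contains at most one point of $F$, and the rest of it has mass at most $\eps'$.

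By convexity it suffices to check (2) for $Z=R$ and $Z=Z_z$. Only points with $r_y\ge Q_y\delta/2$ contribute to \eqref{prim}.

Suppose that $Z=R$ or $z\notin F$. Then $|Z-R|\le C_0\delta$. For $y\notin F$, \eqref{angle} gives $|\eta_y(Z)|\le3C_0^2$, so these points contribute less than $1/40$. For $y\in\gamma\subset F$ it gives $|\eta_y(Z)|\le|\eta_\gamma(R)|+C/Q$, where $C$ depends on $\eta_\gamma$. This point contributes less than $1/40$ if $\eta_\gamma(R)$ is small and $Q$ is then taken large.

Suppose that $z\in F$. The point $y=z$ contributes nothing, since $\eta_z(Z_z)=0$. For the other points, $|\eta_y(Z)|\le CQ$. They lie in a punctured disc of radius $2Q\delta_1$ around $z$. The mass of this disc tends to zero with $\delta_1$, uniformly in $z\in F$.
\end{proof}

For the rest of this section we fix $\bar\mu$ and such collar data.

\begin{lem}\label{linking}
If $m$ is invariant and $|m|\le\bar\mu$, then for every $\gamma\in P(\lambda)$,
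\[
\Big|\int_\gamma\beta_m^{\delta_1}-\lk(\gamma,m)\Big|\le\frac{T(\gamma)}{10}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{pointwise}(2), it suffices to show that $\lim_{\delta\to0}\int_\gamma\beta_m^\delta$ is within $T(\gamma)/20$ of $\lk(\gamma,m)$. The integral does not depend on the primitive, so it is linear in $m$. Write $m=a\gamma+m'$ with $|m'|(\gamma)=0$.

If $\gamma\subset F$, then $\int_\gamma\beta_\gamma^\delta=\rho(\gamma)$ for small $\delta$. Otherwise we may take $\alpha_\gamma=\beta_\gamma^\delta+(1-\chi(r/\delta))d\theta$. Then $\rho(\gamma)-\int_\gamma\beta_\gamma^\delta$ is $T(\gamma)$ times the time average of $d\theta(R)$ on the boundary torus. Its absolute value is at most $C_0T(\gamma)$, and $|a|\le1/(20C_0)$.

It remains to prove that $\int_\gamma\beta_{m'}^\delta=\int_Y\alpha_\gamma\wedge\tau_{m'}^\delta$ tends to $\int\alpha_\gamma(R)\,dm'$. Split $\alpha_\gamma$ by a cutoff function supported in the tube of radius $s$ around $\gamma$. The outer part converges by \eqref{weak}. For the inner part, on the support of $p_y$ we have
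\[
|\alpha_\gamma(Z_y)|\,p_y\le C\delta^{-2}\Big(1+\frac{\delta}{\dist(x,\gamma)}\Big).
\]
The integral of the right side over a transverse disc of radius $O(\delta)$ is bounded independently of $\delta$ and of the position of the disc. So for small $\delta$ the inner part is at most a constant times the $|m'|$-measure of the tube of radius $2s$. This tends to zero with $s$.
\end{proof}

The next lemma is the main estimate. The forms in it need not converge, or even stay bounded, as $\delta\to0$.

\begin{lem}\label{cauchy}
Let $\nu,\mu_1\ge0$ be invariant measures with $\nu+\mu_1\le\bar\mu$. Assume that $\nu$ is diffuse and $|\beta_\nu^{\delta_1}(R)|\le1/4$. For every sufficiently small $\kappa>0$, the forms
\[
\lambda^\delta=\lambda+\beta_\nu^\delta+\kappa\beta_{\mu_1}^\delta
\]
are contact forms for small $\delta$, satisfy $1/2\le\lambda^\delta(Z)\le3/2$ for all $\delta$-admissible $Z$, and
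\[
d(\lambda^{\delta'},\lambda^{\delta''})\longrightarrow0\qquad\text{as }\delta',\delta''\to0.
\]
\end{lem}

\begin{proof}
The bounds on $\lambda^\delta(Z)$ follow from Lemma \ref{pointwise}(2) and $Z=R+O(\delta)$. With \eqref{kernel} they give the contact condition.

Put $\mu=\nu+\kappa\mu_1$ and write $d\lambda^\delta=D\,i_Z\Omega$. Constants may depend on the collar data and on $\nu,\mu_1$, but not on $\kappa\le1$ or $\delta$. We apply Gray's argument with the parameter $\sigma=\log\delta$. Since $\eta_y(E_y)=0$,
\[
\partial_\sigma\lambda^\delta=-b,\qquad b=\int i_{E_y}\tau_y^\delta\,d\mu_x,\qquad h=-\frac{b(Z)}{\lambda^\delta(Z)}.
\]
By \eqref{gray}, we must show that $\int|h|\,d\sigma$ is uniformly small along the trajectories of the field $V$ of \eqref{grayfield}.

\smallskip
\noindent\emph{Step 1: the field $V$.}
We have $|b|\le C\delta D$. Since $\tau_y^\delta(E_y,Z)=\tau_y^\delta(E_y,Z-Z_y)$, we also have $|h|\le C\delta^2D$. From \eqref{prim},
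\[
\delta|\lambda^\delta|\le C\delta+C\int_{r_y\ge\delta/2}\frac{\delta}{r_y}\,d\mu_x\le C\kappa+o(1)
\]
uniformly as $\delta\to0$. Here we used that $\sup_x\nu_x\{r_y\le\sqrt\delta\}\to0$, because $\nu$ is diffuse.

Write $V=V_0+\zeta Z$ with $V_0\in\xi$. On $\xi$ we have $d\lambda^\delta=D\,d\lambda$, so \eqref{grayfield} gives
\[
|V_0|\le \frac CD\big(|h||\lambda^\delta|+|b|\big)\le C\delta,\qquad \zeta=-\frac{\lambda^\delta(V_0)}{\lambda^\delta(Z)}.
\]
Therefore
\begin{equation}\label{slow}
V=\zeta R+O(\delta),\qquad|\zeta|\le C\kappa+o(1).
\end{equation}

\smallskip
\noindent\emph{Step 2: a cancellation.}
Let $z\in D_x$ with $r_z\le A\delta$. Subtracting the identity $d\lambda^\delta(E_z,Z)=0$ from the formula for $b(Z)$ gives
\[
b(Z)=\int\tau_y^\delta(E_y-E_z,Z-Z_y)\,d\mu_x(y)-d\lambda(E_z,Z-R).
\]
The integrand vanishes for $r_y>Q\delta$ and is bounded by $C\dist(y,z)/\delta$. Projection along the flow from $D_x$ to the disc $\{\exp_zw:w\in\xi_z\}$ is uniformly bi-Lipschitz near $z$, fixes $z$, and preserves the transverse measure. Write $\mu^z$ for the transverse measure on the latter disc. We obtain
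\begin{equation}\label{hbound}
|h(x)|\le C_A\delta^2+C\int_{|w|<B\delta}\frac{|w|}{\delta}\,d\mu^z(w),
\end{equation}
where $B$ and $C_A$ depend on $A$.

\smallskip
\noindent\emph{Step 3: summing over scales.}
Let $x(\sigma)$ be a trajectory of $V$, with $\sigma$ increasing. Suppose that at $\sigma=\sigma_1$ it has radius at most $A_0\delta$ in the coordinates of a Reeb trajectory $\ell$. Continue it as $(t(\sigma),v(\sigma))$ in these coordinates. By \eqref{slow},
\[
|\dot t|\le2|\zeta|+C\delta,\qquad|\dot v|\le C|\zeta||v|+C\delta.
\]
Any Reeb trajectory near $\ell$ meets the moving disc $\{t=t(\sigma)\}$ in a point $w(\sigma)$ with $|\dot w|\le C|\dot t||w|$. We take $\kappa$ so small that, for small $\delta$,
\[
|\dot v|\le\tfrac12|v|+C\delta,\qquad|\dot w|\le\tfrac12|w|.
\]
Since $\dot\delta=\delta$, the first inequality keeps $|v|/\delta$ at most $A=\max(A_0,2C)$. So \eqref{hbound} applies for $\sigma\ge\sigma_1$, with $z(\sigma)=\ell(t(\sigma))$. By the second inequality, $q=|w|/\delta$ satisfies $\dot q\le-q/2$. The transverse measure is invariant, so the locally Lipschitz function
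\[
G(\sigma)=\int_{w\ne0}\max(B-q,0)\,d\mu^{z(\sigma)}
\]
satisfies $\dot G\ge\frac12\int_{q<B}q\,d\mu^{z(\sigma)}$ almost everywhere. Together with \eqref{hbound}, this gives
\begin{equation}\label{sum}
\int_{\sigma_1}^{\sigma_2}|h(x(\sigma))|\,d\sigma\le C_Ae^{2\sigma_2}+2CB\,\mu^{z(\sigma_2)}\{0<|w|<Be^{\sigma_2}\}.
\end{equation}

Given $\eps>0$, choose a finite union $F'$ of closed orbits such that all other closed orbits have transverse $\mu$-mass less than $\eps$. Let $\delta'<\delta''$ be small. First apply \eqref{sum} from $\sigma_1=\log\delta'$, with $\ell$ passing through $x(\sigma_1)$ and $A_0=0$. Stop when the disc $\{|w|\le B\delta\}$ first meets $F'$, or at $\log\delta''$ if it never does. If this interval has positive length, the final open disc misses $F'$. Its mass is then at most $\eps$, for small $\delta''$.

On the remaining interval apply \eqref{sum} again, with $\ell$ the orbit in $F'$ that was met. The new $A_0$ is bounded in terms of the previous $A$ and $B$. The mass in \eqref{sum} is now that of a small punctured disc centred on $F'$, and it too is at most $\eps$ for small $\delta''$. None of the constants depends on $F'$. Hence the whole integral is at most $C(\eps+\delta''^2)$, uniformly in the trajectory.
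\end{proof}

\section{Proof of Theorem \ref{ineq}}

We use the elementary spectral invariants of Hutchings.

\begin{thm}[\cite{Hut24}]\label{spectral}
There are diffeomorphism invariants $c_k(\lambda)\in(0,\infty)$, $k\ge1$, of contact forms on closed three-manifolds such that:
\begin{enumerate}
\item $c_k(a\lambda)=ac_k(\lambda)$ for constants $a>0$, and $c_k(\lambda)\le c_k(e^f\lambda)$ for functions $f\ge0$;
\item $c_k(\lambda)$ is a finite sum of periods of closed Reeb orbits;
\item $c_k(\lambda)^2/k\to2\vol(\lambda)$ as $k\to\infty$.
\end{enumerate}
\end{thm}

By (1), $|\log c_k(\lambda)-\log c_k(\lambda')|\le d(\lambda,\lambda')$.

\begin{lem}\label{derivative}
Let $\lambda_s$, $s\in[0,1]$, be a smooth path of contact forms with $c_k(\lambda_s)<\Lambda$. Suppose that $\int_\Gamma\dot\lambda_s<a\int_\Gamma\lambda_s$ for every $s$ and every closed orbit $\Gamma$ of $\lambda_s$ of period at most $\Lambda$. Then $c_k(\lambda_1)\le e^ac_k(\lambda_0)$.
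\end{lem}

\begin{proof}
By compactness, the hypotheses persist for $e^g\lambda_s$ when $g\in C^\infty(Y)$ is $C^\infty$-small. Varying $g$ produces any normal variation of the Reeb field along a simple closed orbit. By the Sard--Smale theorem, we may therefore assume that the pairs $(s,\Gamma)$, with $\Gamma$ a simple closed orbit of $\lambda_s$, form a one-manifold. Almost every $s$ is a regular value of its projection to $[0,1]$.

Hence there are countably many smooth functions $A_j$ on open intervals, each a sum of periods of smooth families of closed orbits, such that for almost every $s$ the Lipschitz function $c(s)=c_k(\lambda_s)$ equals some $A_j(s)$. Almost everywhere on $\{c=A_j\}$ we have $\dot c=\dot A_j$. The derivative of the period of $\Gamma$ is $\int_\Gamma\dot\lambda_s$. So $\dot c\le ac$ almost everywhere. Integrate, and let $g\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
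For diffuse $\nu\ge0$, the forms $\tau_\nu^\delta$ do not depend on the collar data. They are defined for all $\delta$ up to some $\delta_*$ depending only on $\lambda$. The $C^1$-norm of $\tau_\nu^{\delta_*}$ is at most $C\nu(Y)$, so Hodge theory gives a primitive of $C^0$-norm at most $C\nu(Y)$. By \eqref{prim} and $|d\theta(R)|\le C_0$, every $\tau_\nu^\delta$ then has a primitive with $|\beta_\nu^\delta(R)|\le C'\nu(Y)$, where $C'$ depends only on $\lambda$. We use these primitives and put $\kappa_0=\min(1,1/(4C'))$.

Let $m=m_+-m_-$ be the Jordan decomposition; both parts are invariant. Apply Lemma \ref{pointwise} to $\bar\mu=\nu+|m|$. If $m$ is a weighted link, include its orbits in $F$. Put $\beta_m^\delta=\beta_{m_+}^\delta-\beta_{m_-}^\delta$ and
\[
\lambda_s^\delta=\lambda+\beta_\nu^\delta+\kappa\big((1-s)\beta_{m_-}^\delta+s\beta_{m_+}^\delta\big),\qquad s\in[0,1].
\]
Fix $\kappa\le1/100$ so small that Lemma \ref{cauchy} applies for $s=0,1$, and that
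\begin{equation}\label{kappa}
\kappa\,|m|(Y)\,S\le1,\qquad\text{where } S=1+\max|\beta_m^{\delta_1}(R)|.
\end{equation}
For small $\delta$ and admissible $Z$ we have $1/2\le\lambda_s^\delta(Z)\le3/2$ and $|\beta_m^\delta(Z)|\le S$. By \eqref{kernel}, each $\lambda_s^\delta$ is a contact form whose Reeb field is a positive multiple of an admissible field.

Let $\delta_2$ be so small that $d(\lambda_s^\delta,\lambda_s^{\delta_2})\le\kappa$ for $s=0,1$ and all $\delta\le\delta_2$. Fix $k$. By \eqref{gray}, $d(\lambda_0^\delta,\lambda_s^\delta)\le2\kappa S$. Hence $c_k(\lambda_s^\delta)<\Lambda$ for some $\Lambda$ independent of $s$ and $\delta$.

We claim that for small $\delta$, every closed orbit $\Gamma$ of $\lambda_s^\delta$ of period at most $\Lambda$ satisfies
\begin{equation}\label{short}
\int_\Gamma\beta_m^\delta<\frac32\int_\Gamma\lambda\le3\int_\Gamma\lambda_s^\delta.
\end{equation}
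Only the first inequality needs proof. Suppose that it fails for a sequence of orbits with $\delta\to0$. Parametrize them so that $\lambda(\dot\Gamma)=1$. Their periods are then at most $2\Lambda$, and $\dot\Gamma=R+O(\delta)$. So a subsequence converges in $C^1$ to a cover of some $\gamma\in P(\lambda)$. Lemma \ref{pointwise}(2) gives $\int_\gamma\beta_m^{\delta_1}\ge(\frac32-\frac1{20})T(\gamma)$. This contradicts Lemma \ref{linking}, since $\lk(\gamma,m)\le T(\gamma)$.

By \eqref{short} and Lemma \ref{derivative}, $c_k(\lambda_1^\delta)\le e^{3\kappa}c_k(\lambda_0^\delta)$ for some $\delta\le\delta_2$ depending on $k$. It follows that $c_k(\lambda_1^{\delta_2})\le e^{5\kappa}c_k(\lambda_0^{\delta_2})$ for every $k$. Theorem \ref{spectral}(3) gives
\[
\vol(\lambda_1^{\delta_2})\le e^{10\kappa}\vol(\lambda_0^{\delta_2})\le(1+11\kappa)\vol(\lambda_0^{\delta_2}).
\]
This holds for all small $\delta_2$, which we now rename $\delta$. By Stokes' theorem, \eqref{kernel} and \eqref{weak},
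\begin{gather*}
\vol(\lambda_1^\delta)-\vol(\lambda_0^\delta)=2\kappa\int_Y\beta_m^\delta\wedge d\lambda_{1/2}^\delta,\\
\vol(\lambda_0^\delta)\le\frac32\int_Y\lambda\wedge d\lambda_0^\delta\le\frac32\big(\vol(\lambda)+2\big)+o(1).
\end{gather*}
Hence, for small $\delta$,
\[
\int_Y\beta_m^\delta\wedge d\lambda+\int_Y\beta_m^\delta\wedge\tau_\nu^\delta+\frac\kappa2\int_Y\beta_m^\delta\wedge\tau_{|m|}^\delta\le9\vol(\lambda)+18.
\]

The first term equals $\int\lambda\wedge\tau_m^\delta$ and tends to $m(Y)$. The third has absolute value at most $1$ for small $\delta$, by \eqref{kernel} and \eqref{kappa}. The second vanishes if $\nu=0$.

Suppose that $m$ is a weighted link. By \eqref{kernel}, \eqref{weak} and Lemma \ref{pointwise}(2), the second term is within $1/20+o(1)$ of $\int\beta_m^{\delta_1}(R)\,d\nu$. Off the link, $\beta_m^\delta$ converges to the corresponding combination of forms $\alpha_\gamma$. So the last integral is within $1/20$ of $\lk(m,\nu)$, again by Lemma \ref{pointwise}(2). This proves \eqref{crude}.
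\end{proof}

\section{Proof of Theorem \ref{compare}}

We need the uniqueness of fibrations over the circle.

\begin{thm}[\cite{Wal,LB}]\label{fibration}
Let $\beta_0,\beta_1$ be cohomologous closed one-forms with rational periods on a compact connected orientable three-manifold $M$. Suppose that neither the forms nor their restrictions to $\partial M$ have zeros. Then $\Theta^*\beta_1=\beta_0$ for a diffeomorphism $\Theta$ isotopic to the identity.
\end{thm}

\begin{proof}[Proof of Theorem \ref{compare}]
\emph{Step 1: thickening the link.}
By Lemma \ref{collar}, choose angle forms $\eta_i=d\vartheta_i-\omega_i\,dt$ with $w_i|\eta_i(R)|<\eps$ on disjoint tubes of radius $\delta_1$ around the $\gamma_i$. Let $Z_i$ be the corresponding fields. Let $\beta_1$ be a primitive of $\sum w_i\,d\chi(r/\delta_1)\wedge\eta_i$. By \eqref{lkbeta},
\[
\Big|\int\beta_1(R)\,d\mu-1\Big|<2\eps\qquad\text{for all }\mu\in\M(\lambda).
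\]
The average of $\beta_1(R)$ over a sufficiently long time is therefore within $2\eps$ of $1$ at every point. This average differs from $\beta_1(R)$ by $dg(R)$ for a smooth function $g$. After adding $dg$, we may assume that $|\beta_1(R)-1|<2\eps$.

For $\delta$ much smaller than $\delta_1$, put
\[
\beta=\beta_1+\sum w_i\big(\chi(r/\delta)-\chi(r/\delta_1)\big)\eta_i.
\]
Then $|\beta(R)-1|<3\eps$. The form $d\beta$ is supported in the $\delta$-tubes, where it is a nonnegative multiple of $i_{Z_i}\Omega$. There $\beta(Z_i)=\beta_1(Z_i)$ is also within $3\eps$ of $1$, if $\delta$ is small.

Let $\lambda_s=(1-s)\lambda+s\beta$ for $0\le s<1$. At each point, $d\lambda_s$ is a positive multiple of $i_Z\Omega$, where $Z$ is a convex combination of $R$ and $Z_i$. Since $\lambda(Z)=1$ and $|\beta(Z)-1|<3\eps$, each $\lambda_s$ is a contact form. By \eqref{gray},
\begin{equation}\label{inflate}
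d(\lambda,\lambda_s)\le\frac{3\eps}{1-3\eps}\le5\eps\qquad\text{for all }s<1.
\end{equation}
We construct $\beta'$ and $\lambda_s'$ on $Y'$ in the same way, with the same $\delta$.

\smallskip
\noindent\emph{Step 2: identifying $\beta$ with $\beta'$.}
Near $\gamma_i$ the form $\beta_1$ is closed and positive on $R$. By \eqref{lkbeta}, its period is $l_i=\lk(K,\gamma_i)$. Write $\beta_1=l_i\,du$ with $u$ valued in $\R/\Z$, and put
\[
\phi=\vartheta_i+\omega_i\big(T(\gamma_i)u-t\big),\qquad a_i=\omega_iT(\gamma_i).
\]
Then $(u,r,\phi)$ are coordinates on the blow-up near $r=0$. For small $\delta$, on $\{r\le3\delta\}$,
\begin{equation}\label{model}
\beta=l_i\,du+w_i\,\chi(r/\delta)\,(d\phi-a_i\,du).
\end{equation}
For $r\le\delta/2$ this formula does not involve $\phi$. There we interpolate linearly between $\phi$ and the angle of a smooth frame in the same homotopy class. The interpolation is monotone on each meridian. So we may assume that $(u,re^{2\pi i\phi})$ are smooth coordinates on the solid torus.

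Let $\Phi:Y\to Y'$ be the given diffeomorphism. After adding an integer multiple of $u'$ to $\phi'$, it matches the framings defined by $\phi$ and $\phi'$. A push-off of $\gamma_i$ with constant $\phi$ has linking number $\rho(\gamma_i)-a_i$ with $\gamma_i$. Hence $a_i=a_i'$. Also $l_i=l_i'$, because the weights, linking numbers and rotation numbers agree. By uniqueness of tubular neighbourhoods, we may assume that $\Phi$ is the identity in our coordinates. By \eqref{model}, $\Phi^*\beta'=\beta$ on the $3\delta$-tubes.

Let $M$ be the complement of the open $2\delta$-tubes. On $M$, the forms $\beta$ and $\Phi^*\beta'$ are closed, have no zeros, and represent the rational class $\sum w_i[\alpha_{\gamma_i}]$. Their restrictions to $\partial M$ have no zeros, by \eqref{model}. Theorem \ref{fibration} gives $\Theta$ with $\Theta^*\Phi^*\beta'=\beta$ on $M$.

We extend $\Theta$ over the tubes. On $\{\delta\le r\le3\delta\}$, the form $\beta$ is a constant multiple of $dx_1$, for suitable integral linear coordinates $(x_1,x_2)$ on the torus. By uniqueness of collars, applied in the fibres, we may assume that near $\partial M$ the map $\Theta$ has the form
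\[
(r,x_1,x_2)\longmapsto\big(r,\,x_1+c,\,g_{x_1}(x_2)\big).
\]
The loop $g_{x_1}$ of circle diffeomorphisms is contractible, because $\Theta$ is isotopic to the identity. So this torus map is isotopic to the identity through maps that preserve $dx_1$. Insert the isotopy in $\{\delta\le r\le2\delta\}$ and extend by the identity. Then $\Phi\circ\Theta$ is an orientation-preserving diffeomorphism $Y\to Y'$ that pulls $\beta'$ back to $\beta$. We use it to assume that $Y'=Y$ and $\beta'=\beta$.

\smallskip
\noindent\emph{Step 3: joining the thickened forms.}
For $c\in[0,1]$ consider
\[
\lambda_{s,c}=(1-s)\big((1-c)\lambda+c\lambda'\big)+s\beta.
\]
At each point, $d\lambda_{s,c}$ is a positive multiple of $i_Z\Omega$. Here $Z$ is a convex combination of the two Reeb fields $R,R'$ and, on the support of $d\beta$, the field $Z_i$. On each of these fields $\beta\ge1/2$. Hence $\beta(Z)\ge1/2$, while $\lambda(Z)$ and $\lambda'(Z)$ are bounded independently of $s$ and $c$.

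For $s$ near $1$, the forms $\lambda_{s,c}$ are therefore contact forms, and
\[
\frac{\partial_c\lambda_{s,c}(Z)}{\lambda_{s,c}(Z)}=\frac{(1-s)(\lambda'-\lambda)(Z)}{\lambda_{s,c}(Z)}=O(1-s).
\]
By \eqref{gray}, $d(\lambda_s,\lambda_s')\to0$ as $s\to1$. Together with \eqref{inflate} for $\lambda$ and $\lambda'$, this gives $d(\lambda,\lambda')\le10\eps$.
\end{proof}

\end{document}
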